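\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Cyc}{\operatorname{Cyc}}
\newcommand{\Car}{\operatorname{Car}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
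\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\ra}{\rightarrow}
\newcommand{\sub}{\subset}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Pf}{\noindent {\it Proof}}
\newcommand{\ed}{\qed\vspace{3mm}}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{rems}{\vspace{3mm}\noindent {\bf Remarks.}}{\vspace{3mm}}

\title{Homogeneous coordinate rings of Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the graded ring $\oplus_n\Hom(O,\Phi^nO)$ attached to an object $O$ and an
autoequivalence $\Phi$ of a smooth and proper Calabi--Yau category $\CC$ in
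characteristic zero. We assume that objects of $\CC$ extend over discrete valuation
rings, as they do in every admissible subcategory of a smooth projective variety.
Suppose that the objects $\Phi^nO$ generate $\CC$, that $\Hom^*(O,\Phi^nO)$ lies in
degree zero for large $n$, and that the ring is commutative and not nil. We prove that
the ring is then finitely generated and that $\CC$ is the derived category of the
corresponding Calabi--Yau orbifold. We also prove finite generation when, instead of
generating $\CC$, the objects $\Phi^nO$ restrict to line bundles on a family of point
objects.
\end{abstract}

\maketitle

\section{Introduction}

Let $\CC$ be a smooth and proper dg-category over an algebraically closed field $k$
of characteristic zero, let $\Phi$ be an autoequivalence of $\CC$, and let $O$ be an
object. We call the graded algebra
$$R=k\oplus\bigoplus_{n\ge 1}\Hom(O,\Phi^nO)$$
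the {\it homogeneous coordinate ring} of $(\Phi,O)$. For $\CC=D^b(X)$, $O=\OO_X$ and
$\Phi$ the tensor product with an ample line bundle $L$, this is the usual coordinate
ring of $(X,L)$.

Polishchuk \cite{P1} proved that if the powers of a very ample $L$ have no middle
cohomology, then the algebra $\oplus_n H^*(X,L^n)$ carries essentially one nontrivial
$A_\infty$-structure. His aim was to reduce homological mirror symmetry to a statement
about associative algebras. To use his theorem one must already have the variety $X$.
An idea of Seidel (see \cite{Zas}) is to produce it as $\Proj R$, taking for $\CC$ a
Fukaya category, for $O$ a Lagrangian section and for $\Phi$ the monodromy of a
degeneration. In the recent work of Bai and Haney \cite{BH}, which follows a program of
Perutz and Siebert and uses a closed string version of $R$, finite generation comes
from a degeneration to a Stanley--Reisner ring, and smoothness of the mirror is left
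open. On the algebraic side, the theorem of Artin and Zhang \cite{AZ} and the ample
sequences of \cite{BO}, \cite{LO} start from an abelian category in which the objects
$\Phi^nO$ are already known to be ample. This leaves the question of whether one can
see from the spaces $\Hom^*(O,\Phi^nO)$ and their double products that $\CC$ comes
from a variety at all. (For the reconstruction of a given variety from the pair
$(\CC,\Phi)$ see \cite{Ito}.) We show that for Calabi--Yau categories one can, and that
finite generation of $R$ is a part of the conclusion.

Write $\CC=\Perf(\EE)$ for a smooth and proper dg-algebra $\EE$. We say that $\CC$ is
{\it Calabi--Yau of dimension $d$} if its Serre bimodule is isomorphic to the diagonal
bimodule shifted by $d$. We always assume $d\ge 1$. We call $\CC$ {\it indecomposable}
if it has no nontrivial orthogonal decomposition. We will impose the following
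valuative condition.

\vspace{2mm}
\noindent
(V) For every discrete valuation ring $\Lambda\supset k$ with fraction field $K$, each
object of $\Perf(\EE\otimes K)$ comes from an object of $\Perf(\EE\otimes\Lambda)$.
\vspace{2mm}

\noindent
It holds whenever $\CC$ is admissible in $D^b(W)$ for a smooth projective variety $W$:
extend the object to a coherent complex on the regular scheme $W_\Lambda$ and project.

\begin{thm}\label{mainthm}
Let $\CC$ be an indecomposable smooth and proper Calabi--Yau category of dimension $d$
satisfying {\rm (V)}. Assume that

\noindent
(a) the objects $\Phi^nO$, $n\in\Z$, generate $\CC$;

\noindent
(b) $\Hom^i(O,\Phi^nO)=0$ for $i\neq 0$ and $n\gg 0$;

\noindent
(c) $R$ is commutative and has a non-nilpotent element of positive degree.

\noindent
Then $R$ is a finitely generated domain, $\XX=[(\Spec R\setminus\{0\})/\G_m]$ is a
smooth and proper Deligne--Mumford stack of dimension $d$ with trivial canonical
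bundle, and there is an equivalence $\CC\simeq D^b(\XX)$ taking $O$ to $\OO_\XX$ and
$\Phi$ to the tensor product with $\OO(1)$. If (a) holds for every positive power of
$\Phi$, then $\XX=\Proj R$ is a smooth projective variety.
\end{thm}

The powers of an ample line bundle generate the derived category \cite{Or}. So we get
the following characterization.

\begin{cor}
An indecomposable smooth and proper Calabi--Yau category is the derived category of a
smooth projective variety if and only if it satisfies {\rm (V)} and admits a pair
$(\Phi,O)$ for which (b) and (c) hold and (a) holds for all positive powers of $\Phi$.
\end{cor}

\begin{rems} 1. No $t$-structure, stability condition or higher product enters the
hypotheses. The criterion applies, for example, to all Calabi--Yau Kuznetsov components.

\noindent
2. Commutativity cannot be dropped. Some hyperbolic autoequivalences of an elliptic
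curve satisfy (a) and (b) and give rings that are not finitely generated (see \cite{P2}).

\noindent
3. Condition (V) is used only in Lemma \ref{vollem}. We do not know whether it follows
from the other assumptions, and we do not verify it, or smoothness, for any Fukaya
category.
\end{rems}

Theorem \ref{mainthm} is deduced from a result that does not assume generation and
allows $\Proj R$ to be singular. By a {\it chart} for $(\Phi,O)$ we mean a smooth
irreducible affine variety $U$ of dimension $d$, a functor $j:\CC\ra\Perf(U)$ and
isomorphisms $j\Phi\simeq j$, $jO\simeq\OO_U$ with the following two properties.

\vspace{2mm}
\noindent
(C1) For $y\in U(k)$ let $P_y\in\CC$ represent $\Hom(j(-),\OO_y)$. Then the maps
$\Ext^*_U(\OO_y,\OO_{y'})\ra\Hom^*(P_y,P_{y'})$ are isomorphisms.

\noindent
(C2) The induced homomorphism $R\ra\OO(U)[t]$ gives an isomorphism
$R[h^{-1}]\simeq\OO(U)[t^{\pm1}]$ for some homogeneous $h\in R$ of positive degree.
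\vspace{2mm}

\noindent
In mirror symmetry the objects $P_y$ should be the fibers of a torus fibration, with
$O$ a section.

\begin{thm}\label{chartthm}
Let $\CC$ be a smooth and proper Calabi--Yau category of dimension $d$ satisfying
{\rm (V)}. Assume that $R$ is commutative and that $(\Phi,O)$ has a chart. Assume also
that $\Hom^i(O,\Phi^nO)=0$ for $i<0$, $n\gg0$, and that there are a generator $G$ and a
constant $c$ with $\Hom^i(G,\Phi^nG)=0$ for $i<-c$, $n\ge0$. Then

\noindent
(i) the image $S$ of $R$ in $\OO(U)[t]$ is finitely generated and normal, and
$X=\Proj S$ has canonical singularities and trivial canonical bundle;

\noindent
(ii) if in addition $R$ is a domain, $\Hom(O,O)=k$ and (b) holds, then the objects
$\Phi^nO$ generate a subcategory equivalent to $\Perf(\XX)$, with $\XX$ defined as above. If
$\XX$ is smooth and $\CC$ is indecomposable, this subcategory is all of $\CC$.
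\end{thm}

For $\CC=D^b(X)$ and a big line bundle $L$, part (i) is the finite generation of the
section ring of $L$ on a Calabi--Yau variety, which is known from \cite{BCHM}. Zariski's
example \cite{Zar} shows that it is false without the Calabi--Yau condition.

The main step is Proposition \ref{satprop}. It says that $S$ is saturated in the sense
of Shokurov \cite{Sh}. In geometry such statements come from Kawamata--Viehweg
vanishing, which is not available in an abstract category. We reduce modulo $p$ and
show instead that the linear relations satisfied by $S$ are compatible with the Cartier
operator. The use of $p$-th powers of Hochschild classes goes back to Kaledin \cite{Ka}.
Brav, Gao and Wang \cite{BGW} recently combined it with bounds on degrees to prove that
Calabi--Yau dimensions are nonnegative. The passage from Frobenius to adjoint linear
systems is modelled on work of Hara \cite{Ha} and Smith \cite{Sm}. Shokurov conjectured
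that saturation implies finite generation and proved this in dimension at most two;
the toric case is due to Ambro \cite{Am}. In section \ref{fgsec} we prove the case that
we need by reducing it to \cite{BCHM}. The Diophantine idea there is Shokurov's, and
the choice of the boundary follows Luxton and Qu \cite{LQ}.

\vspace{2mm}
\noindent
{\it Convention}. Functors are dg quasi-functors, tensor products of modules are
derived, and ``generate'' allows direct summands. We use freely that over a smooth
dg-algebra (tensored with a commutative ring) a module that is perfect over the ground
ring is perfect. A {\it prime divisor over} a function field is a prime divisor on one of
its smooth projective models, identified with its valuation.

\section{Preliminaries}

\subsection{The orbit algebra}

Replacing $\CC$ by a quasi-equivalent category, we can make $\Phi$ an automorphism.
Then
$$A=\bigoplus_{n\in\Z}\Hom^\bullet(O,\Phi^nO)$$
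is a dg-algebra with an additional {\it internal} grading. The functor
$\Gamma(F)=\oplus_n\Hom^\bullet(O,\Phi^nF)$ identifies the subcategory $\DD$ generated by
the $\Phi^nO$ with the category of perfect graded $A$-modules, and $\Phi$ with the
shift of the internal grading. If (a) holds then finitely many of the $\Phi^nO$ generate
$\CC$. In this case a graded $A$-module belongs to $\CC=\DD$ as soon as its cohomology is
finite-dimensional in each internal degree.

Suppose that $R$ is commutative and that (b) holds for $n\ge n_0\ge1$. Set
$R'=k\oplus R_{\ge n_0}$. The subalgebra $k\oplus\bigoplus_{n\ge n_0}\tau_{\le0}A_n$ of $A$
is quasi-isomorphic to $R'$, so we can restrict $A$-modules to $R'$. Note that $\Spec R$
and $\Spec R'$ agree away from the vertex.

\begin{lem}\label{loclem}
Let $Z\sub\Spec R\setminus\{0\}$ be a quasi-compact $\G_m$-invariant open subset. Let
$j_Z^*$ be the functor from the derived category of graded $A$-modules to
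$D_{qc}([Z/\G_m])$ which restricts to $R'$ and localizes. Then $j_Z^*A(n)=\OO(n)$, and
$j_Z^*$ has a fully faithful right adjoint $j_{Z*}$. As a graded $R'$-module,
$j_{Z*}\FF$ is $R\Gamma(Z,\FF)$.
\end{lem}

\Pf . The cone of $R'\ra A$ has no cohomology in internal degrees $\ge n_0$, so its
localization to $Z$ is zero. This gives the first assertion. The right adjoint is
$\FF\mapsto R\Hom_{R'}(A,R\Gamma(Z,\FF))$. By the same vanishing, evaluation at $1$
identifies this with $R\Gamma(Z,\FF)$. Hence the counit is an isomorphism.
\ed

\subsection{The volume form of a chart}\label{volsec}

Suppose we are given a chart. Put $K=k(U)$ and write $S=\oplus S_nt^n$ with $S_n\sub K$.
The objects $P_y$ are the fibers of the family $\PP\in\Perf(\EE\otimes\OO(U))$ that
corresponds to the module $F\mapsto(jF)^\vee$.

Let $\Lambda$ be a commutative $k$-algebra and $\QQ\in\Perf(\EE\otimes\Lambda)$. The
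Calabi--Yau structure gives a trace $\tr:\Hom^d(\QQ,\QQ)\ra\Lambda$, and a derivation
$\partial$ of $\Lambda$ gives a Kodaira--Spencer class $\ks(\partial)\in\Hom^1(\QQ,\QQ)$.
Both are compatible with localization. Taking $\QQ=\PP$ we set
$$\omega(\partial_1,\ldots,\partial_d)=\tr(\ks(\partial_1)\cdots\ks(\partial_d)).$$
At a point $y$ the map $\ks$ is, up to sign, the identification
$T_yU=\Ext^1_U(\OO_y,\OO_y)=\Hom^1(P_y,P_y)$. So $\omega$ is a $d$-form on $U$, and after
changing its sign if necessary, $\omega_y$ is the trace on
$\bigwedge^dT_yU=\Hom^d(P_y,P_y)$. By Serre duality $\omega$ has no zeros on $U$. For a
prime divisor $E$ over $K$ we write
$$a(E)=\ord_E\omega.$$

\begin{lem}\label{vollem}
Assume {\rm (V)}. For every prime divisor $E$ over $K$ one has $a(E)\ge0$, and there is a
constant $m$ such that $\ord_E(r)\ge-mn$ for all $n$ and all $r\in S_n$.
\end{lem}

\Pf . Let $\Lambda$ be the local ring of $E$ and $\pi$ a uniformizer. Extend $\PP_K$ to an
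object $\QQ$ over $\Lambda$. Computing $\omega$ with $\QQ$, we see that it takes values in
$\Lambda$ on derivations of $\Lambda$. Hence $a(E)\ge0$.

The isomorphism $j\Phi\simeq j$ gives an isomorphism $\theta:\Phi\PP_K\ra\PP_K$. For some
$m$ the map $\pi^m\theta$ extends to $\Phi\QQ\ra\QQ$. For $r\in R_n$ the operator
$f\mapsto\theta^n\circ\Phi^n(f)\circ r$ on $\Hom(O,\PP_K)=K$ is the multiplication by the
image $\ov r\in S_n$ of $r$. So $\pi^{mn}\ov r$ preserves the image of $\Hom(O,\QQ)$, which
is a nonzero finitely generated $\Lambda$-submodule of $K$.
\ed

\subsection{Cyclic powers of bimodules}

In this subsection $\kappa$ is a finite field of characteristic $p>d+1$. Let $\cA$ be a
dg-category over $\kappa$ and $M$ an $\cA$-bimodule. Arrange $p$ copies of $M$ around a
circle and tensor each pair of neighbours over $\cA$, using the bar-resolution. We denote
the resulting complex by $\Cyc(\cA,M)$ and grade it homologically. The group $\Z/p$ acts on
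it by rotation. All morphisms involving such complexes are taken in the derived category of
$\kappa[\Z/p]$-modules.

The construction is a (non-additive) functor on the derived category of bimodules. It is
also functorial in $\cA$ and compatible with tensor products of algebras. For an
endofunctor $\Psi$ we write $\Cyc(\cA,\Psi)$ when $M(a,b)=\Hom^\bullet(a,\Psi b)$. If one
forgets the action, this is the Hochschild complex of $\cA$ with coefficients in
$\Psi^p$. In particular, for a smooth affine variety $U$ of dimension $d$ the complex
$$\Cyc(U):=\Cyc(\OO(U),\OO(U))$$
has homology $\Omega^i(U)$, $0\le i\le d$. By Morita invariance it does not change if we
replace $\OO(U)$ by $\Perf(U)$.

Let $N$ and $N'$ be right $\cA$-modules whose values have finite-dimensional cohomology.
Suppose we have morphisms $\alpha:N'\ra N$ and $\beta:N\otimes_\cA M\ra N'[d]$. We can view
$\beta$ as a morphism of bimodules $M\ra N^*\otimes N'[d]$, and $\alpha$ as a functional on
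$N'\otimes_\cA N^*$. Since $\Cyc(\cA,N^*\otimes N')=(N'\otimes_\cA N^*)^{\otimes p}$, we
get a morphism
$$\sigma(\beta,\alpha)=\alpha^{\otimes p}\circ\Cyc(\beta):\Cyc(\cA,M)\ra\kappa[pd].$$
For $\eta:N\otimes_\cA M\ra N[d]$ we set $\sigma(\eta)=\sigma(\eta,\mathrm{id})$.

\begin{lem}\label{cyclem}
(i) One has $\sigma(\alpha\circ\beta)=\sigma(\beta\circ(\alpha\otimes M))$.

\noindent
(ii) One has $\sigma(0)=0$ and $\sigma(\eta_1\oplus\eta_2)=\sigma(\eta_1)+\sigma(\eta_2)$.

\noindent
(iii) If $(N,\eta)$ is obtained by restricting $(N_1,\eta_1)$ along a morphism of pairs
$(\cA,M)\ra(\cA_1,M_1)$, then $\sigma(\eta)$ is the composition of $\sigma(\eta_1)$ with
$\Cyc(\cA,M)\ra\Cyc(\cA_1,M_1)$.
\end{lem}

\Pf . Apply $\Cyc$ to the two maps $N^*\otimes N'\ra N^*\otimes N$ and
$N^*\otimes N'\ra N'^*\otimes N'$ induced by $\alpha$. This shows that both sides of (i) are
equal to $\sigma(\beta,\alpha)$. On the bar-complex the map
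$\Cyc(\cA,N^*\otimes N)\ra\kappa$ is the supertrace of the product of $p$ operators on the
terms of bar length zero, and it vanishes on the other terms. This gives (ii) and (iii).
\ed

For $x:\kappa[d]\ra\Cyc(\cA,M)$ the composition $\sigma(\eta)x$ lies in the
one-dimensional space $H^{(p-1)d}(\Z/p,\kappa)$. Note that if a complex has no homology
above degree $d$, then a morphism to it from $\kappa[d]$ is the same as an invariant class
in $H_d$. We write $\Car$ for the Cartier operator on top forms, normalized by
$\Car(f^p\theta)=f\Car(\theta)$.

\begin{lem}\label{cartlem}
Let $U$ be a smooth affine variety of dimension $d$ over $\kappa$. Then $\Z/p$ acts trivially
on $H_d\Cyc(U)=\Omega^d(U)$. For $y\in U(\kappa)$,
$\eta\in\Ext^d(\OO_y,\OO_y)=\bigwedge^dT_yU$ and $\theta\in\Omega^d(U)$ one has
$$\sigma(\eta)\theta=\lan\Car(\theta),\eta\ran^p\cdot\gamma,$$
where $\gamma\in H^{(p-1)d}(\Z/p,\kappa)$ is a nonzero class that depends only on $p$ and $d$.
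\end{lem}

\Pf . We can localize and assume that there are \'etale coordinates $z_1,\ldots,z_d$ which are
invertible, with $z_i(y)=1$. Then $\Omega^d(U)$ is spanned by the forms
$f^pz^b\dlog z_1\wedge\ldots\wedge\dlog z_d$ with $0\le b_i<p$. The multiplication by $f$ on
the diagonal bimodule induces an equivariant endomorphism of $\Cyc(U)$, which acts on homology
by $f^p$. Its composition with $\sigma(\eta)$ is $\sigma(f(y)\eta)=f(y)^p\sigma(\eta)$. So we can
take $f=1$, and then by Lemma \ref{cyclem}(iii) we can take $U=\G_m^d$. The even cohomology of
$\Z/p$ is a polynomial ring, so the K\"unneth formula reduces us to the case $d=1$,
$\eta=z\partial_z$.

Put $L=\kappa[z^{\pm1}]$ and use the resolution $(L\otimes L)e\ra L\otimes L$,
$e\mapsto z\otimes z^{-1}-1$. Then $\Cyc(\G_m)$ is the Koszul complex
$$\KK=\kappa[x_i^{\pm1}]\otimes{\textstyle\bigwedge}(e_i),\qquad
de_i=x_ix_{i+1}^{-1}-1,\qquad i\in\Z/p.$$
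Up to sign, $\sigma(\eta)$ takes the coefficient of $e_1\cdots e_p$ and sets all $x_i=1$.
Decompose $\KK=\oplus_b\KK^{(b)}$ by the total degree in the $x_i$. The homology of $\KK^{(b)}$ is
spanned by $z^b$ and $z^b\dlog z$. It is one-dimensional in each of the degrees $0$ and $1$, so the
action on it is trivial.

If $0<b<p$ then no monomial of degree $b$ is fixed by rotation. So $\KK^{(b)}$ is a bounded
complex of free $\kappa[\Z/p]$-modules and has no Tate cohomology. Hence
$\sigma(\eta)(z^b\dlog z)=0$, as required. For $b=0$ we have
$\KK^{(0)}/\kappa\cdot1\simeq\kappa[1]$, and $\sigma(\eta)$ factors through a surjection
$\KK^{(0)}/\kappa\cdot1\ra\kappa[p]$. The only fixed monomial of degree $0$ is $1$, and
$\bigwedge^i(e_1,\ldots,e_p)$ is free for $0<i<p$. So the kernel of this surjection is a bounded
complex of free modules. Thus $\sigma(\eta)\dlog z:\kappa[1]\ra\kappa[p]$ is an isomorphism on Tate
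cohomology, and in particular it is nonzero.
\ed

The last computation is a form of Steenrod's identity $P^0=\mathrm{id}$.

\section{Calculations}

\subsection{Hochschild homology of a cone}

Let $\kappa$ be as above, and let $Y$ be a smooth projective variety of dimension $d$ over
$\kappa$. Let $D$ be an ample $\Q$-divisor with simple normal crossing support. Assume that the
denominators of its coefficients are pairwise coprime and prime to $p$. Choose $a_0\ge1$ such that
$H^{>0}(Y,\lfloor aD\rfloor)=0$ for $a\ge a_0$, and set
\begin{equation}\label{BDeq}
B^D=\kappa\oplus\bigoplus_{a\ge a_0}H^0(Y,\lfloor aD\rfloor).
\end{equation}
Let $\rho$ be a number such that for all $q$ the space $V_q=\Tor_q^{B^D}(\kappa,\kappa)$ lies in
internal degrees $\le\rho q$. Let $\BB$ be the category with the set of objects $\Z$ and with
$\Hom(a,b)=B^D_{b-a}$, and let $\Sigma$ be its automorphism $a\mapsto a+1$. For a nonempty affine open
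subset $V\sub Y$ disjoint from the support of $D$, the restriction of sections gives a
$\Sigma$-invariant functor $\BB\ra\OO(V)$.

\begin{lem}\label{conelem}
Put $q_0=(p-a_0)/\rho-d-2$ and assume that $q_0\ge d$. Then $H_q\Cyc(\BB,\Sigma)=0$ for
$d<q\le q_0$. The map $H_d\Cyc(\BB,\Sigma)\ra\Omega^d(V)$ is injective, and its image is
$H^0(Y,\Omega^d_Y(\lceil pD\rceil))$.
\end{lem}

\Pf . Write $B=B^D$, and let $F_q=B\otimes V_q\otimes B$ be the minimal resolution of the diagonal
$B$-bimodule. It induces a resolution of the diagonal $\BB$-bimodule. This identifies the underlying
complex of $\Cyc(\BB,\Sigma)$ with the part of internal degree $p$ in
$$F_\bullet\otimes_{B\otimes B}B[\lambda^{\pm1}].$$
Here $b\in B_a$ acts on $B[\lambda^{\pm1}]$ by $b$ on the left and by $\lambda^ab$ on the right. The
exponent of $\lambda$ records the object of $\BB$.

Let
$$Z=\Spec B\setminus\{0\}=\Spec_Y\bigoplus_{a\in\Z}\OO_Y(\lfloor aD\rfloor).$$
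Locally on $Y$, let $Y'$ be obtained by extracting the roots of the components of $D$ whose orders are
the denominators, and let $m$ be the product of these denominators. Then $Z=(Y'\times\G_m)/\mu_m$.
Since the denominators are pairwise coprime, $\mu_m$ acts freely. So $Z$ is smooth of dimension $d+1$,
the Euler vector field has no zeros on it, and $\G_m$ acts with finite stabilizers that are
generically trivial.

Localize the above complex to a complex $\KK$ on $Z\times\G_m$. This is the derived pull-back of the
diagonal under $(z,\lambda)\mapsto(z,\lambda z)$. Locally it is quasi-isomorphic to the Koszul complex
of the $d+1$ equations $\lambda z=z$. Near $\lambda=1$ these equations generate the ideal
$(\lambda-1)$, and elsewhere their zero locus has codimension at least $2$. Hence the homology sheaves
of $\KK$ vanish above degree $d$. By the excess intersection formula the $d$-th one is the line bundle
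$\bigwedge^d\Omega'$ on $Z\times\{1\}$, where $\Omega'\sub\Omega^1_Z$ is the annihilator of the Euler
field. It follows that $R\Gamma(\KK)$ has no homology above degree $d$, and that
$H_dR\Gamma(\KK)=H^0(Z,\bigwedge^d\Omega')$.

The sections of internal degree $p$ are the rational $d$-forms $\theta$ on $Y$ such that $\theta t^p$
is regular on $Z$. Along a component $E$ of $D$ with the coefficient $e/m_E$ this condition reads
$m_E\ord_E\theta+m_E-1+pe\ge0$. So these sections form the space
$H^0(Y,\Omega_Y^d(\lceil pD\rceil))$. The same computation for $\OO(V)[t^{\pm1}]$ in place of $B$ is the
Hochschild--Kostant--Rosenberg isomorphism for $V$. Therefore the map to $\Omega^d(V)$ is the
restriction of forms.

It remains to compare the original complex with $R\Gamma(\KK)_p$. One has
$R\Gamma(Z,\OO)_a=B_a$ for $a\ge a_0$. So the natural map between them is a quasi-isomorphism on the
$q$-th terms for $q\le(p-a_0)/\rho$. Since $Z$ is affine over $Y$, it has cohomological dimension at most
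$d$. Hence the map is an isomorphism on homology in degrees $\le q_0$.
\ed

\subsection{Saturation}

In this subsection and the next one we work under the assumptions of Theorem \ref{chartthm}. We use
the notation of section \ref{volsec}, and we write $h$ also for the image of $h$ in $S$. For a
homogeneous element $b=\ov bt^n$ of $K[t^{\pm1}]$ we put $\ord_Eb=\ord_E\ov b$. For a finitely generated
graded subalgebra $B\neq k$ of $S$ we set
$$c_E(B)=\max(-\ord_Eb/\deg b),$$
where $b$ runs over the nonzero homogeneous elements of $B$ of positive degree. This number does not
change when $B$ is replaced by an integral extension.

\begin{prop}\label{satprop}
Let $B\sub S$ be a finitely generated graded subalgebra, $n\ge1$ and $s\in K^*$. Suppose that
$$\ord_Es+a(E)+1+nc_E(B)>0$$
for all prime divisors $E$ over $K$. Then $s\in S_n$.
\end{prop}

\Pf . {\it Step 1. An ample subalgebra.} Enlarging $B$ only weakens the assumption, so we can assume
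that $h\in B$ and $B[h^{-1}]=\OO(U)[t^{\pm1}]$. Let $\ov B$ be the normalization of $B$. Choose a finitely
generated graded subalgebra $B_1\sub R$ that contains $h$ and maps onto $B$. By (C2) the kernel of
$B_1\ra B$ is killed by a power of $h$. So $h^NB_1$ maps injectively to $B$ for $N\gg0$. Also, a power of
$h$ multiplies $\ov B$ into $B$. Thus for $N\gg0$ the algebra $k+h^N\ov B$ is contained in $S$ and lifts
to a subalgebra of $R$.

Let $Y\ra\Proj\ov B$ be a projective resolution, and put $D_B=\sum_{E\sub Y}c_E(B)E$. This divisor is nef
and big, and $\ov B_m=H^0(Y,\lfloor mD_B\rfloor)$. The divisor $F=\dv(h)+\deg(h)D_B$ is effective. By
Kodaira's lemma we can choose $Y$ together with an effective $\Q$-divisor $\Theta$ such that
$nD_B-\Theta$ is ample and the support of $\Theta$ is a simple normal crossing divisor containing the
supports of $F$ and $D_B$. Take $D=nD_B-\epsilon\Theta$ for a small $\epsilon>0$, and perturb its
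coefficients along $\Theta$ so that their denominators become pairwise coprime. Then $D$ is ample,
$\lceil D\rceil=\lceil nD_B\rceil$, and $nD_B-D\ge\delta F$ for some $\delta>0$. The assumption on $s$
gives
$$s\omega\in H^0(Y,\Omega^d_Y(\lceil D\rceil)).$$
For $a\gg0$ we have $H^0(Y,\lfloor aD\rfloor)\sub(h^N\ov B)_{na}$. Put $\Psi=\Phi^n$ and define $B^D$ by
(\ref{BDeq}) over $k$, with $a_0$ large. We get a homomorphism of graded algebras
\begin{equation}\label{lifteq}
B^D\ra\bigoplus_{a\ge0}\Hom(O,\Psi^aO),
\end{equation}
whose composition with $j$ is the inclusion of sections into $K$. We also take $a_0$ so large that
$\Hom^{<0}(O,\Psi^aO)=0$ for $a\ge a_0$. Choose a nonempty affine open subset $V$ of both $U$ and $Y$ which
is disjoint from the support of $D$. Then $s$ is regular on $V$. From now on $j$ denotes the composed functor
$\CC\ra\Perf(V)$.

\vspace{2mm}
\noindent
{\it Step 2. Relations as vanishing compositions.} Suppose that $s\notin S_n$. Then there are distinct
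points $y_1,\ldots,y_l\in V(k)$ and constants $b_i$ such that
$$\sum b_ir(y_i)=0\ \text{ for all }r\in S_n,\qquad \sum b_is(y_i)\neq0.$$
Put $P=\oplus P_{y_i}$ and $O'=\Psi^{-1}O$. The chart gives identifications $\Psi P\simeq P$ and
$\Hom(O',P)=k^l$. Let $\alpha:O'\ra P$ be the vector $(1,\ldots,1)$. Let $\beta:\Psi P\simeq P\ra O'[d]$ be
Serre dual to the functional $(b_i)$ on $k^l$. For $r\in\Hom(O',O)\simeq R_n$ we have
$$\tr(\beta\circ\Psi(\alpha)\circ r)=\sum b_ir(y_i)=0.$$
So Serre duality gives
\begin{equation}\label{rel1}
\beta\circ\Psi(\alpha)=0.
\end{equation}
On the other hand, by (C1) the composition $\alpha\circ\beta$ is a direct sum of the images of some classes
$\eta_i\in\Ext^d_V(\OO_{y_i},\OO_{y_i})$. The trace of the $i$-th summand is $b_i$, so
\begin{equation}\label{rel2}
\alpha\circ\beta=\oplus\eta_i,\qquad
\sum\lan s\omega,\eta_i\ran=\sum b_is(y_i)\neq0.
\end{equation}

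\vspace{2mm}
\noindent
{\it Step 3. Reduction modulo $p$.} We can assume that $O$ is a direct summand of $G$ and that $\EE$ is the
endomorphism algebra of $G$. By \cite{To}, $\EE$ is defined, as a smooth and proper dg-algebra, over a
finitely generated subring $T\sub k$. The remaining data are perfect modules and bimodules, morphisms between
them, varieties, and a homomorphism from a finitely presented algebra. So after enlarging $T$ we can assume that
$\Psi$, $O$, $j$, the isomorphisms $j\Psi\simeq j$ and $jO\simeq\OO_V$, and also $Y$, $D$, $V$, $s\omega$, $y_i$,
$\alpha$, $\beta$, $\eta_i$, are defined over $T$. We can also assume that (\ref{lifteq}), its compatibility with
$j$, (\ref{rel1}) and (\ref{rel2}) hold over $T$, and that $\sum b_is(y_i)$ is invertible in $T$. We will enlarge
$T$ finitely many more times. Below $\kappa$ is the residue field of an arbitrary closed point of $\Spec T$, and $p$
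is its characteristic, which we can make as large as we like.

By relative Serre vanishing we can assume that the fibers of $(Y,D,B^D)$ are as in Lemma \ref{conelem}. The number
$\rho$ can be chosen independently of $\kappa$. Indeed, a Gr\"obner basis of the ideal of $B^D$ spreads out, so all
the fibers degenerate to the same monomial algebra. The Tor spaces can only grow under this degeneration, and for a
monomial algebra there is a linear bound which depends only on the degrees of the generators and relations
(see \cite{ERT}).

Choose $c_0\ge0$ such that over $T$ the diagonal $\EE$-bimodule is a direct summand of an iterated extension of free
bimodules shifted by $[i]$ with $i\le c_0$. Let $w(m)\ge0$ be the least integer such that, over $\kappa$,
$\Hom^i(G,\Psi^mG)=0$ for $i<-w(m)$. The complex $\Hom^\bullet(G,\Psi^{m+m'}G)$ is the tensor product over $\EE$ of
the complexes for $m$ and $m'$. Hence
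$$w(m+m')\le w(m)+w(m')+c_0.$$
Similarly, the Hochschild complex with coefficients in $\Psi^m$ has no homology above degree $w(m)+c_0$. Put
$c_1=c+c_0$ (we may take $c\ge0$) and fix $m_0>2\rho c_1$. After localizing $T$ we have $w(m)\le c$ for
$0\le m\le m_0$. Then
\begin{equation}\label{weq}
w(m)+c_0\le c_1(m/m_0+1)\le\frac{m}{2\rho}+c_1\quad\text{for all }m\ge1.
\end{equation}
Fix $m_1$ such that $m/\rho-2>m/(2\rho)+c_1$ for $m>m_1$. Localize $T$ again, so that over $\kappa$ we have
$\Hom^{<0}(O,\Psi^mO)=0$ for $a_0\le m\le m_1$.

Finally we use the following theorem of Hara \cite[Prop.~3.6 and Cor.~3.8]{Ha}, in its Serre dual form. If $D$ is an
ample $\Q$-divisor with simple normal crossing support on a smooth projective variety $Y$ in characteristic zero, then
for general reductions to large characteristic $p$ the map
$$\Car:H^0(Y,\Omega^d_Y(\lceil pD\rceil))\ra H^0(Y,\Omega^d_Y(\lceil D\rceil))$$
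is surjective. We fix $\kappa$ for which this holds and for which the number $q_0$ of Lemma \ref{conelem} is at least
$\max(d,\,p/(2\rho)+c_1)$. For the rest of the proof we work over $\kappa$, with a model of $\CC$ in which $\Psi$ is
an automorphism. Choose
$$\theta\in H^0(Y,\Omega^d_Y(\lceil pD\rceil))\quad\text{with}\quad\Car(\theta)=s\omega.$$

\vspace{2mm}
\noindent
{\it Step 4. Lifting $\theta$ to $\CC$.} Let $\wt B\ra B^D$ be the minimal free associative dg-resolution. Its
generators of homological degree $q$ form a basis of $V_{q+1}$, so their internal degrees $m$ satisfy
$a_0\le m\le\rho(q+1)$. We lift (\ref{lifteq}) to a homomorphism of dg-algebras
$$\wt B\ra\bigoplus_{a\ge0}\Hom^\bullet(O,\Psi^aO)$$
by induction on $q$. For $q=0,1$ this is possible because (\ref{lifteq}) is a homomorphism. For $q\ge2$ the
obstruction lies in $\Hom^{1-q}(O,\Psi^mO)$. If $m\le m_1$, this space is zero by the choice of $T$. If $m>m_1$, it is
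zero because $q-1\ge m/\rho-2>w(m)$.

Let $\wt\BB$ be the dg-category associated with $\wt B$; it is quasi-equivalent to $\BB$. We have obtained a
dg-functor $\wt\BB\ra\CC$, $a\mapsto\Psi^aO$, which intertwines $\Sigma$ and $\Psi$. This gives morphisms
\begin{equation}\label{chaineq}
\Cyc(\BB,\Sigma)\ra\Cyc(\CC,\Psi)\ra\Cyc(V).
\end{equation}
The composed functor $\wt\BB\ra\Perf(V)$ sends all objects to objects isomorphic to $\OO_V$. Its source lies in
nonpositive cohomological degrees and $\OO_V$ has no self-extensions. So this functor and its $\Sigma$-invariance are
determined by their effect on $H^0$. Thus the composition (\ref{chaineq}) is the map considered in Lemma \ref{conelem}.

By (\ref{weq}) the complex $\Cyc(\CC,\Psi)$ has no homology above degree $q_0$. Hence the first arrow in
(\ref{chaineq}) factors through the quotient truncation of $\Cyc(\BB,\Sigma)$ to homological degrees $\le q_0$. By
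Lemma \ref{conelem} this truncation has no homology above degree $d$. Its $H_d$ contains $\theta$ and embeds into
$\Omega^d(V)$, so the action on it is trivial by Lemma \ref{cartlem}. We obtain a morphism
$$x:\kappa[d]\ra\Cyc(\CC,\Psi)$$
whose image in $\Cyc(V)$ is $\theta$.

\vspace{2mm}
\noindent
{\it Step 5.} Apply Lemma \ref{cyclem} to the modules represented by $P$ and $O'$. Using (\ref{rel1}), (\ref{rel2})
and Lemma \ref{cartlem} we get
$$0=\sigma(\beta\circ\Psi(\alpha))x=\sigma(\alpha\circ\beta)x=\sum_i\sigma(\eta_i)\theta
=\Bigl(\sum_i\lan s\omega,\eta_i\ran\Bigr)^p\gamma.$$
The right-hand side is nonzero. This contradiction shows that $s\in S_n$.
\ed

\subsection{Finite generation}\label{fgsec}

From here on we need only (C2), Lemma \ref{vollem} and Proposition \ref{satprop}. Put $c_E=\sup_Bc_E(B)$. This is
finite by Lemma \ref{vollem}. Call $E$ {\it crepant} if $a(E)=0$. On every smooth projective model $Y$ of $K$ we
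write $K_Y=\dv(\omega)$. This divisor is effective, so every crepant divisor appears on $Y$. Fix such a model
$Y_0\supset U$. A prime divisor meeting $U$ is crepant, and it has $c_E=0$ because $S\sub\OO(U)[t]$ and $h$ is invertible
on $U$. Define a graded algebra $S^\sharp\supset S$ by
$$S^\sharp_n=\{s\in K\ |\ \ord_Es+n\lceil c_E\rceil\ge0\ \text{ for all crepant }E\},\qquad n\ge0.$$

\begin{lem}\label{convlem}
Let $s_1,\ldots,s_l$ be nonzero homogeneous elements of $S^\sharp$. There is a nonzero homogeneous $g_0\in S$ such that
$g_0s_1^{m_1}\cdots s_l^{m_l}$ is integral over $S$ for all $m_1,\ldots,m_l\ge0$.
\end{lem}

\Pf . {\it Step 1. A model with many units.} For each of the finitely many crepant divisors $E\sub Y_0\setminus U$ choose
a homogeneous $s_E\in S$ with $-\ord_Es_E/\deg s_E>\lceil c_E\rceil-1$. Let $U_1\sub U$ be a principal open subset on which
all $s_i$ and $s_E$ are invertible. Choose a smooth projective $Y\supset U_1$ whose boundary is a simple normal crossing
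divisor supporting an ample divisor. Let $H$ be a multiple of this ample divisor such that $H$ is very ample, and so is
$H-E$ for each boundary component $E$. Add to the boundary sufficiently many general members of $|H|$ and of each $|H-E|$.
We get a simple normal crossing divisor $\Delta$ whose complement $V$ is a principal open subset of $U$.

At most $d$ of the added divisors pass through a given point $y$. So each of our linear systems has a member in $\Delta$
which misses $y$, and the members of $|H|$ in $\Delta$ that miss $y$ span $|H|$. It follows that

\vspace{1mm}
\noindent
$(*)$ at each point of $Y$ the components of $\Delta$ have local equations in $\OO(V)^*$, and $\Omega^d_Y(\log\Delta)$ is
generated by a form $\dlog z=\dlog z_1\wedge\ldots\wedge\dlog z_d$ with $z_i\in\OO(V)^*$.
\vspace{1mm}

\noindent
Finitely many such forms suffice for all points. By (C2) there is a homogeneous $g_0\in S$ of positive degree with
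$S[g_0^{-1}]=\OO(V)[t^{\pm1}]$. Write $S$ as an increasing union of finitely generated graded subalgebras $B_\nu$ with
$g_0\in B_\nu$ and $B_\nu[g_0^{-1}]=\OO(V)[t^{\pm1}]$.

\vspace{2mm}
\noindent
{\it Step 2. The cone.} Let $\M$ be the group of homogeneous units of $\OO(V)[t^{\pm1}]$ modulo $k^*$. It is a lattice,
and we write it additively when convenient. Let $\Pi\sub\M\otimes\R$ be the closed convex cone spanned by the elements of
$\M$ that are integral over $S$. We have $\deg\ge0$ on $\Pi$. For every $u\in\M$ the element $g_0^Nu$ lies in $S$ for
$N\gg0$, so $g_0$ is an interior point of $\Pi$. Every interior lattice point is a nonnegative rational combination of the
generators, so it is integral over $S$. It therefore suffices to prove that $s_i\in\Pi$ for all $i$.

We claim that for an interior lattice point $g$ and for $z_i\in\OO(V)^*$ one has
\begin{equation}\label{inteq}
g\cdot\dlog z/\omega\in S.
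\end{equation}
Indeed, for $m\gg0$ the point $g^m/g_0$ is interior, so it is integral over some $B=B_\nu$. Thus for every $E$,
$$m(\ord_Eg+\deg(g)c_E(B))\ge\ord_Eg_0+\deg(g_0)c_E(B)\ge0.$$
If the middle term is positive, we use that $\ord_E(\dlog z)\ge-1$. If it is zero, then $\ord_E\ge0$ on the degree zero
part $\OO(V)$ of $B[g_0^{-1}]$. So $E$ is centered on $V$ and $\ord_E(\dlog z)\ge0$. In both cases Proposition
\ref{satprop} applies and gives (\ref{inteq}).

\vspace{2mm}
\noindent
{\it Step 3. Supporting functionals.} A closed convex set with nonempty interior is the intersection of its supporting
half-spaces at those boundary points where the supporting hyperplane is unique (\cite{Ro}, Thm.~18.8). Let
$q\in\partial\Pi$ be such a point, and let $\ell$ be the supporting functional at $q$. We have to show that
$\ell(s_i)\ge0$. If $\deg q=0$ then $\ell$ is a positive multiple of $\deg$, and there is nothing to prove. So let
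$\deg q>0$.

Choose $g_\nu\in\M\setminus\Pi$ of positive degree whose rays converge to the ray of $q$. Since $g_\nu$ is not integral
over $B_\nu$, there is a discrete valuation $w_\nu$ of $K(t)$ with $w_\nu\ge0$ on $B_\nu$ and $w_\nu(g_\nu)<0$. Passing to a
subsequence, we can assume that the components $E_1,\ldots,E_r$ of $\Delta$ containing the center of $w_\nu|_K$ on $Y$ do
not depend on $\nu$. On $\M$ we then have
$$w_\nu=\sum_{i=1}^r\lambda_{i\nu}\ord_{E_i}+b_\nu\deg,\qquad\lambda_{i\nu}>0.$$
The inequalities $w_\nu(g_0)\ge0>w_\nu(g_\nu)$ show that $r\ge1$. Rescale $w_\nu$ so that $\sum_i\lambda_{i\nu}=1$. The
same inequalities now show that the $b_\nu$ are bounded. So a subsequence converges to a functional
$\sum\lambda_i\ord_{E_i}+b\deg$ with $\lambda_i\ge0$ and $\sum\lambda_i=1$. This limit is nonzero by $(*)$. It is
nonnegative on $\Pi$, because each generator of $\Pi$ is integral over $B_\nu$ for large $\nu$, and it is nonpositive at
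$q$. Hence we can take it as $\ell$.

Let $g$ be an interior lattice point. For large $\nu$ the finitely many elements (\ref{inteq}) given by $(*)$ lie in
$B_\nu$. One of the forms $\dlog z$ generates $\Omega^d_Y(\log\Delta)$ at the center of $w_\nu|_K$. Since $\omega$ has no
zeros or poles on $V$, we get $w_\nu(g)\ge\sum_i\lambda_{i\nu}(1+a(E_i))$. In the limit,
\begin{equation}\label{gapeq}
\ell(g)\ge\mu:=\sum_i\lambda_i(1+a(E_i))\ge1.
\end{equation}

\vspace{2mm}
\noindent
{\it Step 4. Diophantine approximation.} We claim that (\ref{gapeq}) holds for every $u\in\M$ with $\ell(u)>0$. By
Dirichlet's theorem there are real numbers $\xi\to\infty$ and points $q_\xi\in\M$ with $q_\xi-\xi q\to0$. The supporting
hyperplane at $q$ is unique, so the tangent cone of $\Pi$ at $q$ is the half-space $\ell\ge0$. Hence $q+\epsilon u'$ is an
interior point of $\Pi$ for all $u'$ near $u$ and all small $\epsilon>0$. So $q_\xi+u$ is an interior lattice point for large
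$\xi$. Since $\ell(q_\xi+u)\to\ell(u)$, the claim follows.

Take $i$ with $\lambda_i>0$. By $(*)$ there is $u\in\OO(V)^*$ of order $1$ along $E=E_i$ and of order $0$ along the other
divisors among $E_1,\ldots,E_r$. Then $1\ge\lambda_i=\ell(u)\ge\mu\ge1$. So $\lambda_i=1$, the divisor $E$ is crepant, and
$\ell=\ord_E+b\deg$. Moreover $b$ is an integer, since otherwise $0<\ell(tu^{-\lfloor b\rfloor})<1$.

If $E$ meets $U$, then $\ell(h)\ge0$ gives $b\ge0=c_E$. Otherwise $\ell(s_E)\ge0$ gives $b>\lceil c_E\rceil-1$. In both
cases $b\ge\lceil c_E\rceil$. By the definition of $S^\sharp$ this implies that $\ell$ is nonnegative on $s_1,\ldots,s_l$.
\ed

\subsection{Proof of Theorem \ref{chartthm}}

(i) Apply Lemma \ref{convlem} to the powers of one element $s\in S^\sharp_n$. We get
\begin{equation}\label{bdeq}
\ord_Es+nc_E\ge0\quad\text{for all prime divisors $E$ over $K$}.
\end{equation}
Let $D_0=\sum\lceil c_E\rceil E$, the sum being over the crepant divisors on $Y_0$. All other prime divisors on $Y_0$ are
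components of $K_{Y_0}$. So (\ref{bdeq}) shows that for some $\nu_0$ and for all integers $\nu\ge0$,
$$S^\sharp=\bigoplus_{n\ge0}H^0(Y_0,\,n(D_0+(\nu_0+\nu)K_{Y_0})).$$
The divisor $D_0+\nu_0K_{Y_0}$ is $\Q$-linearly equivalent to an effective $\Q$-divisor $\Gamma_0$, and for $\nu\gg0$ the
pair $(Y_0,\Gamma_0/\nu)$ is klt. By \cite[Cor.~1.1.2]{BCHM} the log canonical ring of a projective klt pair is finitely
generated. It has a common Veronese subring with $S^\sharp$. Hence $S^\sharp$ is finitely generated. It is normal, being the
section ring of a divisor.

Next we show that $S=S^\sharp$. Let $s_1,\ldots,s_l$ be homogeneous generators of $S^\sharp$ of positive degree, and let
$g_0$ be as in Lemma \ref{convlem}. By (\ref{bdeq}) we have $c_E=\max_i(-\ord_Es_i/\deg s_i)$. So the $c_E$ are the
multiplicities of the pull-back of an ample $\Q$-Cartier divisor $L$ on $X=\Proj S^\sharp$. Let $\pi:Y\ra X$ be a projective
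resolution. The numbers $F_E=\ord_Eg_0+\deg(g_0)c_E$ are the multiplicities of an effective $\Q$-divisor $F$ on $Y$ and of its
pull-backs. For $m\ge1$ let $B\sub S$ be a finitely generated graded subalgebra over which all the elements $g_0s_i^m$ are
integral. Then
$$c_E(B)\ge c_E-F_E/m\quad\text{for all }E.$$
Now let $s\in S_n^\sharp$ with $n\ge1$. Choose $m$ so large that $(Y,\frac nmF)$ is klt. Since $K_Y$ is effective, $a(E)+1$ is at
least the log discrepancy of $E$ with respect to $Y$. So $a(E)+1>nF_E/m$ for all $E$. Together with (\ref{bdeq}) this is the
assumption of Proposition \ref{satprop}. Hence $s\in S_n$.

Finally, for all large and divisible $m$ the definition of $S^\sharp$ gives
$$H^0(Y,K_Y+m\pi^*L)\sub S_m^\sharp=H^0(X,mL).$$
So $\pi_*\OO_Y(K_Y)=\OO_X$, and the effective divisor $K_Y$ is $\pi$-exceptional. This means that $\omega$ generates the
canonical sheaf of $X$ and that the singularities of $X$ are canonical.

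\vspace{2mm}
\noindent
(ii) Now $R=S$. Apply Lemma \ref{loclem} to $Z=\Spec R\setminus\{0\}$, and put $Q=j_{Z*}\OO_\XX$. We will show that the unit
$A\ra Q$ is an isomorphism.

We claim first that the map
$$\Hom^d(O,O)=H^d(A_0)\ra H^d(Q_0)=H^d(X,\OO_X)$$
of one-dimensional spaces is nonzero. Take $y\in U(k)$ and nonzero morphisms $\alpha:O\ra P_y$, $\beta:P_y\ra O[d]$. By Serre
duality $\alpha\beta\neq0$. The module $\Gamma(P_y)$ is the restriction of $\OO_y[t^{\pm1}]$ along $A\ra\OO(U)[t^{\pm1}]$. By (C2),
$U$ is an open subset of both $\XX$ and $X$, and $j_Z^*\Gamma(P_y)=\OO_y$. The induced map
$$\Ext^d_U(\OO_y,\OO_y)=\Hom^d(P_y,P_y)\ra\Ext^d_\XX(\OO_y,\OO_y)$$
is the identity. So $\beta$ goes to a nonzero class in $\Ext^d(\OO_y,\OO)$, while $\alpha$ goes to a surjection $\OO\ra\OO_y$. By
Serre duality on the Gorenstein variety $X$ their composition is nonzero in $H^d(X,\OO_X)$. This proves the claim.

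The functional $Q_0\ra H^d(X,\OO_X)[-d]\simeq k[-d]$ defines a morphism of $A$-modules $Q\ra A^*[-d]$, where $A^*$ is the graded
dual. By the claim, the composition $A\ra Q\ra A^*[-d]$ induces on cohomology a nonzero multiple of the Serre pairing of $\CC$. So
it is an isomorphism, and $A$ is a direct summand of $Q$. Since $j_{Z*}$ is fully faithful, the unit is an isomorphism on $Q$,
and therefore on $A$.

Thus $j_Z^*$ is fully faithful on $\DD$. The bundles $\OO(n)$ generate $\Perf(\XX)$ because $Z$ is quasi-affine. Hence
$\DD\simeq\Perf(\XX)$. If $\XX$ is smooth then $\DD$ is smooth and proper, so it is admissible in $\CC$. In a Calabi--Yau category
the left and right orthogonals to a subcategory coincide. So $\DD$ is an orthogonal summand of $\CC$.
\ed

\subsection{Proof of Theorem \ref{mainthm}}

Let $f\in R$ be a non-nilpotent homogeneous element of positive degree. Lemma \ref{loclem} gives a functor $j_f^*$ from $\CC$ to
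perfect graded $R_f$-modules, where $R_f=R[f^{-1}]$. It takes $O$ to $R_f$ and $\Phi$ to the shift of the grading.

First we show that $R_f$ is finitely generated. Since $\CC$ is smooth, $j_f^*$ is given by a perfect graded bimodule over $\EE$ and
$R_f$. The ring $R_f$ is the filtered union of its finitely generated graded subalgebras containing $f^{\pm1}$. Perfect modules and
isomorphisms between them descend along filtered unions. So $j_f^*$, together with the isomorphisms $j_f^*O\simeq R_f$ and
$j_f^*\Phi\simeq j_f^*(1)$, is defined over one such subalgebra $\Lambda$. But then $R\ra R_f$ factors through $\Lambda$, and hence
$R_f=\Lambda$.

Next we show that $R_f$ is regular. Let $\mathfrak m$ be maximal among the proper homogeneous ideals of $R_f$. The graded components
of $R_f/\mathfrak m$ are finite-dimensional. By (a), the image of this module under the right adjoint of $j_f^*$ lies in $\CC$. Applying
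$j_f^*$ we see that $R_f/\mathfrak m$ is perfect over $R_f$. So the local ring at $\mathfrak m$ is regular. The singular locus is closed
and $\G_m$-invariant, so it is empty.

Thus the scheme $W=\Spec R\setminus\{0\}$ is nonempty, locally of finite type and smooth. Choose a homogeneous $h$ of positive degree such
that $R_h=\OO(U)[t^{\pm1}]$, where $U$ is a smooth irreducible affine variety and $t$ has some degree $e\ge1$. Let $j:\CC\ra\Perf(U)$ be the
component of degree zero of $j_h^*$. Then $j\Phi^e\simeq j$ and $jO\simeq\OO_U$, and the right adjoint of $j$ is fully faithful by Lemma
\ref{loclem}. In particular $\Hom^*(P_y,P_y)=\bigwedge^*T_yU$, so $\dim U=d$ by Serre duality. We have constructed a chart for $(\Phi^e,O)$.

By (a) we can take $G=\oplus_{|i|\le N}\Phi^iO$ for some $N$. For $n\ge0$ the complex $\Hom^\bullet(G,\Phi^nG)$ is a sum of components $A_m$
with $m\ge-2N$. By (b) the cohomology of these components lies in a fixed range of degrees. So Theorem \ref{chartthm}(i) applies to
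$(\Phi^e,O)$. It shows that the image $S$ of $R$ in $R_h$ is a finitely generated normal domain of dimension $d+1$.

The scheme $Z=\Spec S\setminus\{0\}$ is the closure in $W$ of the irreducible open subset $\Spec R_h$. Since $W$ is smooth, $Z$ is a connected
component of $W$. So $\XX=[Z/\G_m]$ is a smooth and proper Deligne--Mumford stack, and Lemma \ref{loclem} applies to $Z$. For
$\FF\in D^b(\XX)$ the module $j_{Z*}\FF$ has finite-dimensional cohomology in each internal degree, so it belongs to $\CC$. Thus $j_{Z*}$ embeds
$D^b(\XX)$ into $\CC$, with the left adjoint $j_Z^*$. Since $\CC$ is Calabi--Yau, the image is an orthogonal summand. Since $\CC$ is
indecomposable, $j_Z^*:\CC\ra D^b(\XX)$ is an equivalence. It takes $O$ to $\OO_\XX$ and $\Phi$ to the tensor product with $\OO(1)$.

It follows that $R_n=H^0(\XX,\OO(n))=S_n$ for $n\ge1$. So $R=S$ is a finitely generated domain. Comparing the Serre functors we see that the
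canonical bundle of $\XX$ is trivial.

Finally, let $m$ be divisible by the orders of all stabilizers on $\XX$. If some point has a nontrivial stabilizer, then a nontrivial character of
this stabilizer defines a sheaf orthogonal to all the bundles $\OO(mn)$. So if (a) holds for $\Phi^m$, all stabilizers are trivial and
$\XX=\Proj R$.
\ed

\end{document}
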